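# Leray solutions of the Navier–Stokes–Maxwell system in the plane, and in space with arbitrarily weak hyperdissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional incompressible Navier–Stokes–Maxwell system with Ohm's law has a global weak solution for every initial datum of finite energy. The same holds in three dimensions with dissipation $(-\Delta)^\alpha$, for every $\alpha\in(1,3/2]$. A truncation estimate for the Joule dissipation shows that electromagnetic energy can lose compactness only on a set of zero capacity. The momentum equation then shows that such a set carries no force.

## 1. The problem and the result

We consider, on $(0,\infty)\times\mathbb R^d$ and with $\nu>0$,

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nu(-\Delta)^\alpha u+\nabla\pi=j\times B, &&\operatorname{div}u=0,\\
&\partial_tE-\operatorname{curl}B=-j,\qquad \partial_tB+\operatorname{curl}E=0, &&\operatorname{div}B=0,\\
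&j=E+u\times B .
\end{aligned}\tag{1.1}
$$

All fields take values in $\mathbb R^3$, with $\partial_3=0$ when $d=2$. The conductivity and the speed of light have been scaled to $1$.

For $\alpha=1$, the existence of Leray-type solutions with data in $L^2$ has been open in both dimensions $2$ and $3$. The problem is stated in [2, 3, 4] and, as recently as September 2026, in [10]. The energy bounds $j$ and $B$ only in $L^2$, and Maxwell's equations do not smooth, so the Lorentz force is a product of two weakly convergent sequences.

The best previous results known to us are the following.

* For $d=2$, $\alpha=1$, Masmoudi [15] proved global well-posedness for $u_0\in L^2$ and $E_0,B_0\in H^\sigma$, $0<\sigma<1$. Germain, Ibrahim and Masmoudi [9], after Ibrahim and Keraani [11], allowed fields that are logarithmically better than $L^2$, locally in time or for small data.
* For $d=3$, $\alpha=1$, Arsénio and Gallagher [2] constructed global weak solutions when $(E_0,B_0)$ is small in $\dot H^\sigma$, $1/2\le\sigma<3/2$.
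* For $d=3$ and large data, Kang, Lee and Nguyen [12] proved global well-posedness with $\alpha=3/2$ and $E_0,B_0\in H^\sigma$, $\sigma>0$.
* In one dimension, Yu [18] constructed finite-energy solutions of the compressible system. In [19] he studies compactness and Lorentz defects when the velocity is prescribed.

**Theorem.** *Assume that $d=2$ and $\alpha=1$, or that $d=3$ and $1<\alpha\le 3/2$. Let $u_0,E_0,B_0\in L^2(\mathbb R^d)$ with $\operatorname{div}u_0=\operatorname{div}B_0=0$. Then (1.1) has a global distributional solution with these data such that*

$$
u\in C_w([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^\alpha),\qquad E,B\in C([0,\infty);L^2),
$$

*and, for every $t\geq 0$,*

$$
\tfrac12\|(u,E,B)(t)\|_2^2+\int_0^t\big(\nu\|u\|_{\dot H^\alpha}^2+\|j\|_2^2\big)\le\tfrac12\|(u_0,E_0,B_0)\|_2^2 .
$$

*The solution is a limit of the approximations of Section 2. Their electromagnetic fields converge strongly in $L^q_{loc}$ for $q<2$, and their energy defect is carried by a space-time set of Hausdorff dimension at most $1+d-2\alpha$.*

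This settles the planar existence problem. In three dimensions it lowers the exponent needed for large-data existence from $3/2$ to any $\alpha>1$, and it requires no regularity of the data. The case $d=3$, $\alpha=1$ is not covered, and we make no claim of uniqueness.

**Method.** The starting point is the way Abbatiello, Bulíček and Kaplický [1] remove the entropy defect in the Navier–Stokes–Fourier system. They truncate the solution of a parabolic equation with an $L^1$ source. A test function living where the truncation is active then bounds the dissipation on that set by the data on the same set.

We apply this idea to the momentum equation, whose source $j\times B$ is only integrable, in order to bound the Joule dissipation $|j|^2$. Pointwise truncation would destroy the condition $\operatorname{div}u=0$. We therefore truncate at a stopping scale, in the spirit of Lipschitz truncation [5].

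Each stopping cube sees essentially one direction of propagation. As a result, the defect grows along each light ray at a rate at most $C(1+|u|)$ (Sections 3–5). This rate is integrable along all rays outside a family of zero capacity (Section 6). The remaining defect exerts no force (Section 7), which is a concentration-cancellation in the sense of DiPerna and Majda [7].

## 2. Approximation

Write $F=(E,B)$ and $\mathcal AF=(\operatorname{curl}B,-\operatorname{curl}E)$. Let $(u^n,F^n,j^n)$ solve (1.1) with the given data and with $\nu(-\Delta)^\alpha$ replaced by

$$L_n=\nu(-\Delta)^\alpha+n^{-1}\Delta^2 .$$

Such a solution is obtained by contraction in the class $u\in C_tL^2\cap L^2_tH^2$, $F\in C_tL^2$. Indeed, on an interval of length $\tau\le1$,
$$\|u\|_{L^2_tL^\infty}\le C\tau^{1/8}\|u\|_{C_tL^2\cap L^2_tH^2}.$$
This controls $j$ and $u\otimes u$ in $L^2_tL^2$, and $j\times B$ in $L^2_tL^1\subset L^2_tH^{-2}$, with a small factor.

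The momentum equation may be tested with any divergence-free field in $L^2_tH^2$. In particular,

$$
\tfrac12\|(u^n,F^n)(t)\|_2^2+\int_0^t\big(\langle L_nu^n,u^n\rangle+\|j^n\|_2^2\big)=\tfrac12\|(u_0,F_0)\|_2^2, \tag{2.1}
$$

so the solution is global.

For each $T$, the derivative $\partial_tu^n$ is bounded in $L^2(0,T;H^{-3})$. By the Aubin–Lions lemma, a subsequence satisfies, on every bounded time interval,

$$
u^n\to u\ \text{ in }C_{w}L^2\text{ and in }L^2_tL^4_{loc},\qquad u^n\rightharpoonup u\ \text{ in }L^2_tH^\alpha,\qquad j^n\rightharpoonup j\ \text{ in }L^2_{t,x}.
$$

By Duhamel's formula, $F^n(t)\rightharpoonup F(t)$ for every $t$, where $F\in C_tL^2$ solves Maxwell's equations with current $j$. Ohm's law, the constraints, the initial data and the energy inequality pass to the limit.

Set $G^n=F^n-F$ and $h^n=(j-j^n,0)$. Then

$$
G^n(t)=\int_0^te^{(t-t')\mathcal A}h^n(t')\,dt'\rightharpoonup0\quad\text{for every }t. \tag{2.2}
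$$

Passing to a subsequence, we have weak limits in the sense of measures,

$$|G^n|^2\rightharpoonup\mathfrak e,\qquad (j^n-j)\times(B^n-B)\rightharpoonup\mathfrak f .$$

From now on fix $T$, put $\Omega=(0,T)\times\mathbb R^d$, and write $y=(t,x)$. Constants may depend on $d,\alpha,\nu,T$ and the initial energy.

Since $|\int\phi\cdot d\mathfrak f|\le C\|\phi\|_{L^2(\mathfrak e)}$, we have $|\mathfrak f|\ll\mathfrak e$. For divergence-free $z\in C_c^\infty(\Omega)$,

$$
\int_\Omega\Big(-u\cdot\partial_tz+\nu(-\Delta)^{\frac\alpha2}u\cdot(-\Delta)^{\frac\alpha2}z+(u\cdot\nabla u-j\times B)\cdot z\Big)=\int z\cdot d\mathfrak f . \tag{2.3}
$$

We must prove that $\mathfrak f=0$.

A *cube* will mean a space-time cube $Q=I\times X$, where $I$ is a time interval and $X\subset\mathbb R^d$. For a space-time set $S$ we write $\|\cdot\|_S$ for the $L^2(S)$ norm, and $\operatorname{avg}$ denotes a mean value.

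Test the identity $\frac12\partial_t|F^n|^2+\operatorname{div}(E^n\times B^n)=-j^n\cdot E^n$ with a spatial cutoff. For a cube $Q\subset\Omega$ of side $r\le1$, this gives

$$
\sup_{t\in I}\int_X|F^n|^2\,dx\le\frac Cr\int_{I\times3X}\big(|F^n|^2+|j^n|^2\big). \tag{2.4}
$$

## 3. The defect travels along rays

Write $\mathcal A=-\sum_l\mathsf A_l\partial_l$ with real symmetric matrices $\mathsf A_l$. The spectral decomposition of the symbol is

$$\sum_l\xi_l\mathsf A_l=\sum_{\iota\in\{-1,0,1\}}\iota|\xi|\,\Pi_\iota(\xi).$$

Differentiating in $\xi_l$ gives $\Pi_\iota\mathsf A_l\Pi_\iota=\iota\frac{\xi_l}{|\xi|}\Pi_\iota$.

The set of group velocities is $\mathcal V=S^{d-1}\cup\{0\}$. For real $\psi\in C(\mathcal V)$ and $D=-i\nabla$, let

$$P_\psi=\sum_\iota\psi(\iota D/|D|)\,\Pi_\iota(D).$$

These operators are self-adjoint, preserve real fields, commute with $\mathcal A$, and satisfy $P_\psi P_{\psi'}=P_{\psi\psi'}$.

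We use Tartar's commutation lemma [17]: the commutator of multiplication by $\phi\in C_0(\mathbb R^d)$ with a $0$-homogeneous Fourier multiplier that is continuous on the sphere is compact on $L^2$.

Suppose that $\mathcal C(t)$ are uniformly bounded compact operators and that $a^n$ is bounded in $L^2(\Omega)$. Then $\int\langle\mathcal C(t)G^n,a^n\rangle dt\to0$, by (2.2) and dominated convergence. We call such expressions *compact terms*.

The next lemma is a version of the construction of Tartar [17] and Gérard [8].

**Lemma 3.1.** *Along a subsequence, there are a finite measure $\mu\ge0$ on $\Omega\times\mathcal V$, with marginal $\mathfrak e$, and a function $b\in L^2(\mu)$ with the following properties.*

*(a) For $\phi\in C_c(\Omega)$ and $\psi\in C(\mathcal V)$,*
$$\int\phi\,P_\psi G^n\cdot G^n\to\int\phi\psi\,d\mu,\qquad\int\phi\,P_\psi G^n\cdot h^n\to\int\phi\psi\,b\,d\mu .$$

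*(b) With $\omega$ the variable in $\mathcal V$, we have $\partial_t\mu+\omega\cdot\nabla_x\mu=2b\mu$, with zero initial value.*

*(c) If $\psi\psi'=0$, then $P_\psi G^n\otimes P_{\psi'}G^n\rightharpoonup0$ as measures.*

*Proof.* (a) Extract a subsequence along which all these limits exist. For $\phi,\psi\ge0$, the first integral equals $\int\phi|P_{\sqrt\psi}G^n|^2$ up to a compact term. Its limit is therefore a positive bilinear form, which defines $\mu$.

For a finite sum $a=\sum\phi_i\psi_i$, commutation gives $\|\sum\phi_iP_{\psi_i}G^n\|_\Omega^2\to\int a^2d\mu$. The second limit is thus a bounded functional on $L^2(\mu)$, which defines $b$.

(b) Let $g=\Pi_\iota G^n$ and $\phi\in C_c^\infty([0,T)\times\mathbb R^d)$. Then

$$
\frac d{dt}\langle\phi P_\psi g,g\rangle=\Big\langle\Big(\partial_t\phi+\sum_l\partial_l\phi\,\mathsf A_l\Big)P_\psi g,g\Big\rangle+\langle\phi P_\psi\Pi_\iota h^n,g\rangle+\langle\phi P_\psi g,\Pi_\iota h^n\rangle .
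$$

Up to compact terms, $\mathsf A_l$ may be replaced by $\Pi_\iota\mathsf A_l\Pi_\iota$. Sum over $\iota$, integrate in time using $G^n(0)=0$, and apply (a).

(c) Let $g=\Pi_\iota P_\psi G^n$ and $g'=\Pi_{\iota'}P_{\psi'}G^n$. Let $\phi\in C_c^\infty(\Omega)$ and let $V$ be a constant matrix.

If $\iota=\iota'$, the two scalar multipliers have product zero, so $\int\langle\phi Vg,g'\rangle dt$ is a compact term.

If $\iota\ne\iota'$, use that $\partial_tg+i\iota|D|g$ is bounded in $L^2(\Omega)$, and likewise for $g'$. With $\langle D\rangle=(1-\Delta)^{1/2}$, the operators
$$\phi\langle D\rangle^{-1},\qquad \phi|D|\langle D\rangle^{-1}-\phi,\qquad |D|\phi\langle D\rangle^{-1}-\phi$$
are compact. Hence

$$
0=\int\frac d{dt}\langle\phi V\langle D\rangle^{-1}g,g'\rangle\,dt=i(\iota'-\iota)\int\langle\phi Vg,g'\rangle\,dt+\text{compact terms}.\qquad\square
$$

The weak limit of $|P_\psi G^n|^2$ is the marginal of $\psi^2\mu$, which is at most $C\mathfrak e$. So the limits in (a) and (c) may also be tested with the indicator of a cube $Q\Subset\Omega$ such that $\mathfrak e(\partial Q)=0$.

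Let $\Gamma=\mathbb R^d\times\mathcal V$ be the space of rays. For $\gamma=(x,\omega)$ put $\gamma(t)=(t,x+t\omega)$, and identify $(t,\gamma)$ with $(\gamma(t),\omega)$. In these coordinates, (b) reads $\partial_t\mu=2b\mu$.

Let $\lambda$ be the marginal on $\Gamma$ of the finite measure $2|b|\mu$, and disintegrate $2b\mu=\sigma_\gamma(dt)\lambda(d\gamma)$. Integrating the equation in time gives $\mu=m\,dt\,d\lambda$ with $m(t,\gamma)=\sigma_\gamma((0,t))$. Consequently,

$$
\mu=m\,dt\,d\lambda,\qquad0\le m\le1,\qquad m(t,\gamma)=\int_0^t2bm\,dt'\quad\text{for }\lambda\text{-a.e. }\gamma. \tag{3.1}
$$

For a measure on $\Gamma$, a bar denotes the image of its product with $dt|_{(0,T)}$ under $(t,\gamma)\mapsto\gamma(t)$. Thus $\mathfrak e\le\bar\lambda$.

We also need a form of the classical bilinear $L^2$ estimate for transversal waves.

**Lemma 3.2.** *Let $\psi,\psi'\in C(\mathcal V)$ have disjoint supports. For any family of disjoint cubes $Q\subset\Omega$ of side $r$,*

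$$\sum_Q\|P_\psi G^n\|_Q^2\,\|P_{\psi'}G^n\|_Q^2\le C_{\psi,\psi'}\,r^2 .$$

*Proof.* The square root of the sum is the $L^2$ norm of a tensor product over $\bigcup_Q Q\times Q$. We use Minkowski's inequality, formula (2.2), and a finite partition of unity on $\mathcal V$. It then suffices to treat scalar free waves
$$g=e^{-it\iota|D|}g_0,\qquad g'=e^{-it\iota'|D|}g_0',\qquad\|g_0\|_2=\|g_0'\|_2=1,$$
whose velocities are separated by a hyperplane. After a rotation, there are $a\in\mathbb R$ and $c>0$ such that

$$\iota\xi_1/|\xi|\ge a+c\ \text{ on }\operatorname{supp}\hat g_0,\qquad\iota'\zeta_1/|\zeta|\le a\ \text{ on }\operatorname{supp}\hat g_0' .$$

Fix the remaining components of $\xi$ and $\zeta$. Each of these two inequalities then defines an interval. On the product of the two intervals, the map
$$(\xi_1,\zeta_1)\mapsto(\xi_1+\zeta_1,\ \iota|\xi|+\iota'|\zeta|)$$
is injective, and its Jacobian has modulus at least $c$. Plancherel's theorem gives

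$$\int_{\mathbb R^2}\|g(t,x_1,\cdot)\|_2^2\,\|g'(t,x_1,\cdot)\|_2^2\,dt\,dx_1\le C/c .$$

The same bound holds for every translate of $g'$ in $(t,x_1)$. Integrating over translations of size at most $2r$ in each variable proves the lemma. $\square$

## 4. The truncation estimate

In this section we omit the index $n$. Put $\theta=1/2$ if $d=2$, and $\theta=\alpha-1$ if $d=3$. Thus $0<\theta\le1/2$ and $d-2\alpha<1-\theta$.

Let $0<\ell<1$. Let $S=\rho_\ell*$ be a standard radial mollifier supported in $\{|x|\le\ell\}$, and let $\mathbb P$ be the Leray projector. The operator
$$\mathcal T=(\mathrm{Id}-S)\mathbb P$$
is self-adjoint and has divergence-free range.

By the mean value property, the Newtonian kernel agrees with its mollification for $|x|>\ell$. Away from the origin, the kernel of $\mathcal T$ is therefore bounded by $C|x|^{-d}\mathbf 1_{|x|\le\ell}$.

For a smooth function $\varphi$, define

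$$
v=\mathcal Tu=u-Su,\qquad U=(2S-S^2)u,\qquad w=\mathcal Tv=u-U,\qquad R=\mathcal T(\varphi v)-\varphi w .
$$

The commutator $R$ satisfies

$$
|R(x)|\le C\int_{|x-x'|\le\ell}\frac{|\varphi(x)-\varphi(x')|}{|x-x'|^d}\,|v(x')|\,dx' . \tag{4.1}
$$

**Proposition 4.1.** *There are sets $Z_{n,\ell}\subset(0,T)$ with $|Z_{n,\ell}|\le C\ell^{\theta/4}$ and the following property. Let $0<\delta<1$, and let $\varphi\in C_c^\infty(\Omega;[0,1])$ satisfy $|\nabla_{t,x}\varphi|\le C_0\delta/\ell$ and $|\nabla_x^2\varphi|\le C_0(\delta/\ell)^2$. Then*

$$
\int_{\Omega\cap\{t\notin Z_{n,\ell}\}}\varphi|j|^2\le\int_\Omega\varphi|E+U\times B|^2+2\int_\Omega|j||B||R|+C\big(\delta^\theta+\ell^{\theta/4}\big),
$$

*where $C$ depends on $C_0$ but not on $n,\ell,\delta$.*

*Proof.* Test the momentum equation with $\mathcal T(\varphi v)=\varphi w+R$. Ohm's law gives

$$(j\times B)\cdot w=-|j|^2+j\cdot(E+U\times B)\le-\tfrac12|j|^2+\tfrac12|E+U\times B|^2 .$$

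Put $\mathcal N=\int(u\cdot\nabla u)\cdot(\varphi w+R)\,dx$. With integrals over $\mathbb R^d$, we obtain

$$
\begin{aligned}
\frac d{dt}\int\varphi|v|^2+\int\varphi|j|^2\le{}&\int\varphi|E+U\times B|^2+2\int|j||B||R|\\
&+\int\partial_t\varphi\,|v|^2-2\langle L_nv,\varphi v\rangle+2|\mathcal N| .
\end{aligned}\tag{4.2}
$$

This also holds for $\varphi\equiv1$, in which case $R=0$. We will use
$$\|v\|_{\dot H^{a'}}+\|w\|_{\dot H^{a'}}\le C\ell^{a-a'}\|u\|_{\dot H^a},\qquad 0\le a'\le a\le2 .$$

*The viscous term.* For $a=1+\beta\in\{\alpha,2\}$,

$$\langle(-\Delta)^av,\varphi v\rangle=\langle(-\Delta)^\beta\nabla v,\varphi\nabla v\rangle+\langle(-\Delta)^\beta\nabla v,v\otimes\nabla\varphi\rangle .$$

The first term is nonnegative if $\beta=0$. If $0<\beta\le1$, we use the pointwise inequality $2g(-\Delta)^\beta g\ge(-\Delta)^\beta(g^2)$ of [6]. It bounds the first term below by
$$-\tfrac12\|(-\Delta)^\beta\varphi\|_\infty\|\nabla v\|_2^2\ge-C\delta^{2\beta}\|u\|_{\dot H^a}^2 .$$

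The $L^2$ and $\dot H^1$ norms of $v\otimes\nabla\varphi$ are at most $C\delta\ell^\beta\|u\|_{\dot H^a}$ and $C\delta\ell^{\beta-1}\|u\|_{\dot H^a}$, respectively. By interpolation, the second term has modulus at most $C\delta\|u\|_{\dot H^a}^2$. Together with (2.1), this gives

$$\int_0^T\big(-\langle L_nv,\varphi v\rangle\big)_+dt\le C\delta^\theta . \tag{4.3}$$

*The convective term.* Let $N(t)=\|u(t)\|_{H^\alpha}$ and $Y(t)=\|v(t)\|_2^2$. We have

$$\mathcal N=-\tfrac12\int|w|^2u\cdot\nabla\varphi+\int\varphi\,(u\cdot\nabla U)\cdot w+\int(u\cdot\nabla u)\cdot R .$$

The Sobolev and Young inequalities, with (4.1), give

$$\|u\|_6\le CN,\qquad\ell^{-1}\|w\|_3+\|\nabla U\|_3\le C\ell^{-1/2}N,\qquad\|w\|_2+\ell^{1/2}\|R\|_3\le CY^{1/2}.$$

Therefore

$$|\mathcal N|\le C\ell^{-1/2}Y^{1/2}N^2 . \tag{4.4}$$

*Good times.* Since $d-2\alpha<1-\theta$, the Cauchy–Schwarz inequality in Fourier variables gives $\|U\|_\infty^2\le C\ell^{\theta-1}N^2$. Use (4.2) and (4.4) with $\varphi\equiv1$. As $Y\le C$ and $\theta\le1/2$, we get

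$$Y'\le C\ell^{\theta-1}(1+N^2).$$

Set $\tau=\ell^{2-\theta/4}$. Let $Z=Z_{n,\ell}$ consist of the times $t_0\in(0,T)$ for which $t_0\le2\tau$ or

$$\int_{(t_0-2\tau,\,t_0+2\tau)\cap(0,T)}(1+N^2)\,dt>\ell^{2-\theta/2}.$$

By Chebyshev's inequality, $|Z|\le C\ell^{\theta/4}$.

If $t_0\notin Z$, there is $t_1\in(t_0-2\tau,t_0-\tau)$ with $Y(t_1)\le C\ell^2N(t_1)^2\le C\ell^{2-\theta/4}$. Integrating from $t_1$ gives $Y(t)\le C\ell^{1+\theta/2}$ for $|t-t_0|\le\tau$. At these times, (4.4) gives $|\mathcal N|\le C\ell^{\theta/4}N^2$.

Finally, multiply (4.2) by $\big(1-\tau^{-1}\operatorname{dist}(t,(0,T)\setminus Z)\big)_+$ and integrate in time. The convective term contributes at most $C\ell^{\theta/4}$. The time derivatives of the two cutoffs contribute at most $C(\tau^{-1}+\ell^{-1})\ell^2\le C\ell^{\theta/4}$. With (4.3), this proves the proposition. $\square$

## 5. The growth rate of the defect

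Extend functions on $\Omega$ by zero, and define

$$\mathcal M_rf(t_0,x_0)=\Big(\operatorname*{avg}_{|t-t_0|<r}\Big(\operatorname*{avg}_{|x-x_0|<2r}|f|^4\Big)^{1/2}\Big)^{1/2}.$$

The next proposition bounds $b$ by the size of the *limit* velocity, however large the $u^n$ may be.

**Proposition 5.1.** *Let $\mathcal K\subset\Omega$ be compact and $M\ge1$. Let $\tilde u:\mathcal K\to\mathbb R^3$ satisfy $|\tilde u|\le M$. Suppose that*

$$\Theta(r):=\sup_{y\in\mathcal K}\mathcal M_r\big(u-\tilde u(y)\big)(y)\to0$$

*along a sequence $r\to0$. Then $|b|\le CM$ holds $\mu$-a.e. on $\mathcal K\times\mathcal V$, with $C$ independent of $\mathcal K$ and $M$.*

*Proof.* Fix $\psi_1,\psi_2\in C(\mathcal V;[0,1])$ with $\psi_2=1$ near $\operatorname{supp}\psi_1$. Put

$$G_1=P_{\psi_1}G^n,\qquad G_2=P_{\psi_2}G^n,\qquad G_3=G^n-G_2 .$$

We shall prove, with $C$ independent of $\psi_1$ and $\psi_2$, that

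$$\Big|\int_{\mathcal K\times\mathcal V}b\psi_1\,d\mu\Big|\le CM\int_{\mathcal K\times\mathcal V}\psi_2\,d\mu . \tag{5.1}$$

This suffices. The hypothesis passes to compact subsets of $\mathcal K$, and we may let $\psi_1,\psi_2$ tend to the indicator of any closed subset of $\mathcal V$. The measures $(CM\pm b)\mu$ are then nonnegative on compact rectangles in $\mathcal K\times\mathcal V$, and hence on all its Borel subsets.

Below, $r$ runs through the given sequence, and $o(1)$ denotes a quantity with $\lim_{r\to0}\limsup_{n\to\infty}|o(1)|=0$.

Let $p=2$ if $d=2$, and $p=6/(5-2\alpha)$ if $d=3$. Then $H^\alpha\subset W^{1,p}$. Set

$$\kappa=\frac p2+2-d>0,\qquad\epsilon=\frac\kappa{2p},\qquad\eta=\Theta(r)^{1/2}+r^\epsilon,$$

and, for $k\ge0$,

$$r_k=2^{-k}r,\qquad\eta_k=2^{-\epsilon k}\eta\ge r_k^\epsilon,\qquad\delta_k=\eta_k^{1/4},\qquad\ell_k=\delta_k^2r_k .$$

We take $r$ so small that $\delta_0\le1/4$.

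**Step 1: choice of a grid.** Consider a dyadic grid in $\mathbb R^{1+d}$ whose cubes of generation $k$ have side $r_k$. Let $\mathcal E$ be the set of points that, for some $k$, lie within $\delta_kr_k$ of the boundary of their cube of generation $k$.

As in [16], translate the grid by a uniformly distributed vector in $[0,r]^{1+d}$. Each point belongs to $\mathcal E$ with probability at most $C\sum_k\delta_k\le C\eta^{1/4}$. By the theorems of Fubini and Fatou, we can choose a translation, and a subsequence in $n$ depending on $r$, such that all cube boundaries are $\mathfrak e$-null and

$$\|G_1\|_{\mathcal E}=o(1). \tag{5.2}$$

Let $\mathcal D$ be the union of the cubes of generation $0$ that meet $\mathcal K$. For small $r$ we have $\mathcal D\Subset\Omega$. In each of these cubes choose a point $y_Q\in\mathcal K$, and put $\bar u=\tilde u(y_Q)$ on $Q$. Define

$$V(E,B)=(E+\bar u\times B,\,0),\qquad q^n=(u^n-\bar u)\times B^n=j^n-E^n-\bar u\times B^n .$$

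Then $\|q^n\|_{\mathcal D}\le CM$, and on $\mathcal D$,

$$h^n=-VG_2-VG_3-(q^n,0)+\big[(j,0)-VF\big].$$

Multiply by $G_1$, integrate over $\mathcal D$, and let $n\to\infty$. The bracket is a fixed $L^2$ function and $G_1\rightharpoonup0$, so it contributes nothing. The term with $G_3$ contributes nothing by Lemma 3.1(c). Since $\mathcal D$ shrinks to $\mathcal K$ as $r\to0$, we obtain

$$\Big|\int_{\mathcal K\times\mathcal V}b\psi_1\,d\mu\Big|\le2M\|G_1\|_{\mathcal D}\|G_2\|_{\mathcal D}+\int_{\mathcal D}|q^n||G_1|+o(1). \tag{5.3}$$

Moreover,

$$\|G_i\|_{\mathcal D}^2\le\int_{\mathcal K\times\mathcal V}\psi_2\,d\mu+o(1),\qquad i=1,2. \tag{5.4}$$

**Step 2: stopping cubes.** Let $Q=I\times X\subset\mathcal D$ have generation $k$. Put $u_Q(t)=\operatorname{avg}_Xu^n(t)$ if $k\ge1$, and $u_Q=\bar u$ if $k=0$. Define

$$a_Q(t)=\big(\operatorname{avg}_X|u^n(t)-u_Q(t)|^4\big)^{1/4},\qquad A_Q=\big(\operatorname{avg}_Ia_Q^2\big)^{1/2}.$$

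For $k=0$, the strong convergence of $u^n$ gives $\lim_nA_Q\le C\Theta(r)$. Hence $A_Q\le\eta_0$ for small $r$ and large $n$.

The *stopping cubes* are the maximal cubes $Q\subset\mathcal D$ with $A_Q>\eta_k$, where $k$ is the generation of $Q$. They are disjoint and have $k\ge1$. Let $O$ be their union.

Call a cube in $\mathcal D$ *visited* if it is not strictly contained in a stopping cube. Comparison with the parent cube shows that $A_Q\le C\eta_k$ for every visited cube. Set

$$W_k=\sum_{Q\text{ visited, of generation }k}a_Q(t)\mathbf 1_Q,\qquad W=\sum_{k\ge0}W_k .$$

By (2.4) and the bounded overlap of the sets $I\times3X$,

$$\|W_kF^n\|_{\mathcal D}\le C\eta_k,\qquad\|WF^n\|_{\mathcal D}\le C\eta . \tag{5.5}$$

Telescoping the spatial means, and using Lebesgue's differentiation theorem, we get

$$|u^n-\bar u|\le CW\ \text{ a.e. on }\mathcal D\setminus O,\qquad|u_Q-\bar u|\le CW\ \text{ on each stopping cube }Q. \tag{5.6}$$

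**Step 3: a stopping cube sees one direction.** For $k\geq1$, the Sobolev–Poincaré inequality gives $a_Q\le Cr_k^{1-d/p}\|\nabla u^n\|_{L^p(X)}$. Since $p\ge2$, Minkowski's inequality yields

$$\sum_{Q\text{ of generation }k}A_Q^p\le Cr_k^{p/2-d}\sum_I\Big(\int_I\|\nabla u^n\|_p^2\,dt\Big)^{p/2}\le Cr_k^{\kappa-2}.$$

There are therefore at most $Cr_k^{\kappa/2-2}$ stopping cubes of generation $k$. It follows that $|O|=o(1)$. By the Cauchy–Schwarz inequality and Lemma 3.2, it also follows that

$$\sum_{Q\text{ stopping}}\|G_1\|_Q\|G_3\|_Q\le C_{\psi_1,\psi_2}\sum_kr_k^{\kappa/4}=o(1).$$

Call a stopping cube *selected* if $\|G_3\|_Q\le\|G_1\|_Q$, and let $O_1$ be the union of the selected cubes. The last estimate gives $\|G_3\|_{O_1}^2+\|G_1\|_{O\setminus O_1}^2=o(1)$. Since $F^n=F+G_2+G_3$ and $\|F\|_O=o(1)$, we conclude that

$$\|G_1\|_{O\setminus O_1}=o(1),\qquad\|F^n\|_{O_1}\le\|G_2\|_{\mathcal D}+o(1). \tag{5.7}$$

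**Step 4: the current on the selected cubes.** In each selected cube $Q$ of generation $k$, take a smooth cutoff that vanishes within $\delta_kr_k/2$ of $\partial Q$ and equals $1$ at distance at least $\delta_kr_k$ from $\partial Q$. Let $\varphi_k$ be the sum of these cutoffs. Proposition 4.1 applies to $\varphi_k$ with $\ell=\ell_k$ and $\delta=\delta_k$. Denote the corresponding fields by $U_k$ and $R_k$.

We have $2\ell_k\le\delta_kr_k/2$. So $R_k$ vanishes outside the selected cubes of generation $k$. Inside such a cube $Q$, both $R_k$ and $\varphi_k^{1/2}(U_k-u_Q)$ depend only on the values of $u^n-u_Q$ in $Q$. Apply Hölder's inequality with exponents $4/3$ and $4$ in (4.1) and in the convolution defining $U_k$. On $Q$ this gives

$$\varphi_k^{1/2}|U_k-u_Q|+|R_k|\le C(r_k/\ell_k)^{d/4}a_Q\le C\eta_k^{-1/2}W_k .$$

By (5.5) and (5.6), the right-hand side in Proposition 4.1 is at most

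$$C\int\varphi_k(M^2+W^2)|F^n|^2+C\big(\eta_k^{1/2}+\delta_k^\theta+\ell_k^{\theta/4}\big).$$

Put $Z=\bigcup_kZ_{n,\ell_k}$ and $\mathcal E'=\mathcal E\cup(Z\times\mathbb R^d)$. Sum over $k$, using $\mathbf 1_{O_1\setminus\mathcal E}\le\sum_k\varphi_k\le\mathbf 1_{O_1}$. We obtain

$$\|j^n\|_{O_1\setminus\mathcal E'}\le CM\|F^n\|_{O_1}+o(1). \tag{5.8}$$

Also $|Z|=o(1)$, and $G_1$ is bounded in $L^\infty_tL^2$. With (5.2), this gives $\|G_1\|_{\mathcal E'}=o(1)$.

**Step 5: conclusion.** We split the last integral in (5.3) into three parts.

* On $\mathcal D\setminus O$, the $L^2$ norm of $q^n$ is $o(1)$, by (5.5) and (5.6).
* On $(O\setminus O_1)\cup\mathcal E'$, the $L^2$ norm of $G_1$ is $o(1)$.
* On $O_1\setminus\mathcal E'$, the $L^2$ norm of $q^n$ is at most $CM\|G_2\|_{\mathcal D}+o(1)$, by (5.7) and (5.8).

Now (5.3) and (5.4) give (5.1). $\square$

## 6. The defect lives on a set of zero capacity

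Let $s=d-2\alpha\in[0,1)$, and define

$$\mathcal I(y)=|y|^{-1-s},\qquad K(\varrho)=1+\int_0^1(\tau+\varrho)^{-1-s}d\tau,\qquad\Phi(\gamma)=\int_\Gamma K(|\gamma-\gamma'|)\,d\lambda(\gamma').$$

The function $K(\varrho)$ is comparable to $1+\varrho^{-s}$ if $s>0$, and to $\log(2+1/\varrho)$ if $s=0$. For $L\in\mathbb N$, let $\lambda_L$ be the restriction of $\lambda$ to $\{\Phi\le L\}$.

**Lemma 6.1.** *For $0<r\le1$, we have $\int\mathcal M_rf\,d\bar\lambda_L\le C_L\|f\|_{L^2_tH^\alpha}$.*

*Proof.* The Bessel kernel of order $\alpha$ is bounded by a multiple of $J(x)=|x|^{\alpha-d}(1+|x|)^{-d}$. Hence $|f|\le CJ*_xg$, where $g\ge0$ and $\|g\|_{L^2}=\|f\|_{L^2_tH^\alpha}$. Put

$$g_1(t,x)=\Big(\operatorname*{avg}_{|t'-t|<r}g(t',x)^2\Big)^{1/2},\qquad g_2(t,x)=\Big(\operatorname*{avg}_{|x'-x|<5r}g_1(t,x')^2\Big)^{1/2}.$$

Both functions have the same norm in $L^2(\mathbb R^{1+d})$ as $g$.

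To estimate $\mathcal M_rf(t_0,x_0)$, split $g$ at $|x-x_0|=4r$. By Minkowski's inequality, the outer part contributes at most $C(J*g_1)(t_0,x_0)$. For the inner part, use Young's inequality and $\|J\mathbf 1_{|x|<6r}\|_{4/3}\le Cr^{\alpha-d/4}$. This part contributes at most

$$Cr^\alpha\inf_{|x-x_0|<r}g_2(t_0,x)\le C(J*g_2)(t_0,x_0).$$

Thus $\mathcal M_rf\le CJ*(g_1+g_2)$. Since $J*J\le CK(|\cdot|)$, the Cauchy–Schwarz inequality gives

$$\Big(\int\mathcal M_rf\,d\bar\lambda_L\Big)^2\le C\|g\|_2^2\iint\!\int_0^TK\big(|x-x'+t(\omega-\omega')|\big)\,dt\,d\lambda_L\,d\lambda_L .$$

As in Kaufman's proof of the projection theorem [13], we use

$$\int_0^TK(|a+t\zeta|)\,dt\le CK(|a|+|\zeta|).$$

This is clear if $|a|\ge2T|\zeta|$. Otherwise $|\zeta|$ is comparable to $|a|+|\zeta|$, and $|a+t\zeta|\ge|\zeta||t-t_*|$ for some $t_*$. The inequality then follows because $s<1$.

The triple integral is therefore at most $C\int\Phi\,d\lambda_L\le CL\lambda(\Gamma)$. $\square$

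**Proposition 6.2.** *The measure $\mathfrak e$ is carried by $\mathcal P=\{y\in\Omega:(\mathcal I*\bar\lambda)(y)=\infty\}$.*

*Proof.* Fix $L$, and choose $u_i\in C_c^\infty(\Omega)$ with $u_i\to u$ in $L^2_tH^\alpha$. Letting $r\to0$ in Lemma 6.1 shows that $(u_i)$ is Cauchy in $L^1(\bar\lambda_L)$. Let $\tilde u$ be a Borel representative of its limit. We have

$$\mathcal M_r(u-\tilde u(y))(y)\le\mathcal M_r(u-u_i)(y)+\mathcal M_r(u_i-u_i(y))(y)+|u_i(y)-\tilde u(y)| .$$

By Lemma 6.1, the left-hand side tends to $0$ in $L^1(\bar\lambda_L)$ as $r\to0$. It therefore tends to $0$ almost everywhere along a sequence.

By Egorov's theorem and inner regularity, $\bar\lambda_L$-almost all of $\Omega$ is covered by countably many compact sets on each of which this convergence is uniform and $M-1\le|\tilde u|\le M$ for some integer $M$. Apply Proposition 5.1 on each of these sets. We obtain

$$|b|\,m\le C\big(1+|\tilde u(\gamma(t))|\big)m\qquad\text{for }dt\,d\lambda_L\text{-a.e. }(t,\gamma).$$

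Since $\tilde u\in L^1(\bar\lambda_L)$, the function $t\mapsto\tilde u(\gamma(t))$ is integrable for $\lambda_L$-a.e. $\gamma$. Gronwall's lemma applied to (3.1) gives $m(\cdot,\gamma)=0$ for these rays.

As $L$ is arbitrary, $\mu$ is carried by the rays with $\Phi(\gamma)=\infty$. Finally, $|\gamma(t)-\gamma'(t')|\le C(|t-t'|+|\gamma-\gamma'|)$, so

$$\int_0^T\mathcal I\big(\gamma(t)-\gamma'(t')\big)\,dt'\ge c\big(K(|\gamma-\gamma'|)-1\big).$$

Integrating in $\gamma'$ shows that every ray with $\Phi(\gamma)=\infty$ lies in $\mathcal P$ for $0<t<T$. $\square$

## 7. A set of zero capacity carries no force

For a compact set $\Sigma\subset\mathbb R^{1+d}$, let $\operatorname{Cap}\Sigma$ be the reciprocal of the infimum of $\int(\mathcal I*\Lambda)\,d\Lambda$ over probability measures $\Lambda$ on $\Sigma$. We use two classical facts about Riesz potentials [14, Chapters I–II].

* If $\operatorname{Cap}\Sigma>0$, then $\Sigma$ carries an equilibrium measure $\Lambda$ of mass $\operatorname{Cap}\Sigma$. It satisfies $\mathcal I*\Lambda\le2^{1+s}$ everywhere. It also satisfies $\mathcal I*\Lambda\ge1$ on $\Sigma$ outside a set of zero capacity, and in particular Lebesgue-a.e. on $\Sigma$.
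* Capacity is continuous along decreasing sequences of compact sets.

The set $\mathcal P$ is Lebesgue-null, because $\mathcal I*\bar\lambda$ is locally integrable. Every compact $\Sigma\subset\mathcal P$ has zero capacity. Otherwise its equilibrium measure would give
$$\infty=\int(\mathcal I*\bar\lambda)\,d\Lambda=\int(\mathcal I*\Lambda)\,d\bar\lambda<\infty .$$

**Proposition 7.1.** *The restriction of $\mathfrak f$ to every compact $\Sigma\subset\mathcal P$ is zero.*

*Proof.* Take the equilibrium measure of the closed $1/i$-neighbourhood of $\Sigma$, and mollify it at scale $1/i$. This gives smooth functions $\Lambda_i\ge0$, with supports shrinking to $\Sigma$, such that

$$\|\Lambda_i\|_1\to0,\qquad\mathcal I*\Lambda_i\le C,\qquad\mathcal I*\Lambda_i\ge1\ \text{ on }\Sigma . \tag{7.1}$$

*A divergence-free kernel.* Let $\chi$ be a smooth cutoff on $\mathbb R^{1+d}$ that equals $1$ near $0$ and is supported in $\{|y|<\frac12\operatorname{dist}(\Sigma,\partial\Omega)\}$. Define the $3\times3$ matrix kernel

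$$\mathcal O=(\Delta_x\mathrm{Id}-\nabla_x\otimes\nabla_x)\,\frac{\chi(y)|y|^{1-s}}{1-s}.$$

Its columns are divergence-free in $x$. By the homogeneity of its singularity,
$$|\mathcal O|\le C\mathcal I,\qquad|\hat{\mathcal O}(\zeta)|\le C(1+|\zeta|)^{-2\alpha}\quad(\zeta\in\mathbb R^{1+d}).$$

Let $\mathrm{Id}_d$ be the projection onto the first $d$ coordinates. Near the origin,

$$\mathcal O=\mathcal I\Big[\Big(d-(1+s)\frac{|x|^2}{|y|^2}\Big)\mathrm{Id}-\mathrm{Id}_d+(1+s)\frac{x\otimes x}{|y|^2}\Big]\ge\mathcal I\Big(d-1-(1+s)\frac{|x|^2}{|y|^2}\Big)\mathrm{Id}.$$

The last factor in parentheses is at least $1-s$ if $d=3$. It equals $t^2/|y|^2$ if $d=2$. Put $\mathcal I'=0$ if $d=3$, and $\mathcal I'=\mathcal I\,\mathbf 1_{|x|>2|t|}$ if $d=2$. Then, for some $c>0$ and all $y\ne0$,

$$\mathcal O\ge(c\,\mathcal I-C\mathcal I'-C)\,\mathrm{Id}. \tag{7.2}$$

We claim that $\mathcal I'*\bar\lambda$ is bounded. For $d=2$, write $y-\gamma(t')=(\tau,a+\tau\omega)$ with $\tau=t-t'$. If $|a+\tau\omega|>2|\tau|$, then $|\tau|<|a|$. Also $|y-\gamma(t')|\ge|a|/2$. So each ray contributes at most $4$, which proves the claim. It follows that $\mathcal I'*\Lambda_i\to0$ in $L^1(\bar\lambda)$.

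The symmetric matrices $H_i=\mathcal O*\Lambda_i$ are uniformly bounded. By (7.1) and (7.2), a subsequence converges weak-$*$ in $L^\infty(\Sigma,\bar\lambda)$ to a matrix field $H\ge c\,\mathrm{Id}$.

*The test fields.* Let $\phi\in C_c^\infty(\mathbb R^{1+d};\mathbb R^3)$ and $z_i=\mathcal O*(\phi\Lambda_i)$. For large $i$, these fields are divergence-free and belong to $C_c^\infty(\Omega)$. They are uniformly bounded and tend to zero pointwise outside $\Sigma$.

Since $\hat{\mathcal I}$ is a positive multiple of $|\zeta|^{-2\alpha}$,

$$\|z_i\|_{H^\alpha(\mathbb R^{1+d})}^2\le C\int|\zeta|^{-2\alpha}|\widehat{\phi\Lambda_i}|^2\le C_\phi\int(\mathcal I*\Lambda_i)\Lambda_i\to0 .$$

We have $\alpha\ge1$, and $u\cdot\nabla u$ and $j\times B$ are integrable on $\Omega$. So the left-hand side of (2.3), with $z=z_i$, tends to zero. By dominated convergence outside $\Sigma$, we conclude that $\int_\Sigma z_i\cdot d\mathfrak f\to0$.

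For every $\varrho>0$,

$$|z_i(y)-H_i(y)\phi(y)|\le C_\phi\int|y-y'|\,\mathcal I(y-y')\Lambda_i(y')\,dy'\le C_\phi\big(\varrho+\varrho^{-s}\|\Lambda_i\|_1\big).$$

Hence $z_i-H_i\phi\to0$ uniformly. Since $|\mathfrak f|\ll\mathfrak e\le\bar\lambda$, we may pass to the limit and obtain
$$\int_\Sigma H\phi\cdot d\mathfrak f=0\qquad\text{for every }\phi .$$
As $H$ is positive definite $|\mathfrak f|$-a.e. on $\Sigma$, the restriction of $\mathfrak f$ to $\Sigma$ is zero. $\square$

**Proof of the Theorem.** By Proposition 6.2 and $|\mathfrak f|\ll\mathfrak e$, the measure $\mathfrak f$ is carried by $\mathcal P$. By Proposition 7.1 and inner regularity, $\mathfrak f=0$ on $\Omega$.

Since $T$ is arbitrary, (2.3) is the momentum equation on $(0,\infty)\times\mathbb R^d$, with the pressure given by de Rham's theorem. The other equations, the initial data and the energy inequality were obtained in Section 2.

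All compact subsets of the Borel set $\mathcal P$ have zero capacity. By Frostman's lemma, its Hausdorff dimension is at most $1+s=1+d-2\alpha$.

Finally, any weak $L^2$ limit $g$ of $|G^n|$ satisfies $g^2dy\le\mathfrak e$. Since $\mathfrak e$ is singular, $g=0$. Thus $G^n\to0$ in $L^1_{loc}$, and by interpolation in $L^q_{loc}$ for every $q<2$. $\square$

**Remark.** In three dimensions the proof uses $\alpha>1$ through the three strict inequalities $\theta>0$, $\kappa>0$ and $s<1$. All three become equalities at $\alpha=1$, so that case needs a further idea.
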